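# Sharp bounds for wild ramification in fields of moduli of three-point covers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a three-point cover whose monodromy group has order exactly divisible by $p^n$. For $p$ odd, we prove that the upper ramification breaks at $p$ of the field of moduli of $f$ are at most $n-1$, and that this is optimal for every $n$. For $p=2$ we obtain $n-\frac12$. No hypothesis is made on the group or on its Sylow subgroups. The case $n=1$ is Wewers's tameness theorem. We also prove a non-abelian version of Fontaine's ramification bound, which for three-point covers of degree $d$ is logarithmic in $d$.

## 1. Introduction

A *three-point cover* is a connected finite cover $f:Y\to\mathbb P^1$ over $\overline{\mathbb Q}$ which is étale outside $\{0,1,\infty\}$. Its *field of moduli* is the fixed field of the stabilizer of its isomorphism class. A *$G$-cover* is a Galois cover with an identification of its group with $G$; isomorphisms of $G$-covers must be equivariant. The field of moduli of any cover is contained in that of its Galois closure, viewed as a $G$-cover.

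We use Serre's upper numbering [Se]. A number field has *breaks $\le b$ at $p$* if the ramification groups of index $\nu>b$ above $p$ of its Galois closure are trivial. Thus "breaks $\le 0$" means tame.

### Previous results

Let $f$ be a three-point $G$-cover, and let $P$ be a Sylow $p$-subgroup of $G$, of order $p^n$.

* Beckmann [Be]: if $n=0$, then $p$ is unramified in the field of moduli.
* Wewers [We, Theorem 1 and §4.3]: if $n=1$, then $p$ is at most tamely ramified.
* Obus [O1, Theorem 1.3]: if $P$ is cyclic and $G$ is $p$-solvable, the breaks are $<n$.
* Obus [O2, Theorem 1.1]: the breaks are $<n$ if $P$ is cyclic, $|N_G(P)/C_G(P)|=2$, and some branching index is prime to $p$ (with $p\ne3$ if exactly one is).

To my knowledge these are the best previous general results. All of them require $P$ to be cyclic, and for $n\ge2$ they impose further conditions.

### New results

**Theorem A.** *Let $G$ be any finite group, let $p^n$ exactly divide $|G|$ with $n\ge1$, and let $f$ be a three-point $G$-cover. The breaks at $p$ of its field of moduli are at most*

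1. *$n-1$, if $p$ is odd;*
2. *$n-\frac12$, if $p=2$;*
3. *$n-2+\frac1p+\frac1{p-1}$, if the Sylow $p$-subgroups of $G$ are not cyclic.*

*The same bounds therefore hold for every three-point cover with monodromy group $G$. The bound in (1) is attained for every odd $p$ and every $n$.*

So Obus's conclusion holds for all groups and all primes, with a smaller bound. The new content is the case $n\geq 2$; for $n=1$ we quote Wewers. For $p=2$ and $n\ge 2$ the optimal bound lies between $n-1$ and $n-\frac12$, and we do not determine it.

The second theorem applies to arbitrary base curves and to non-Galois covers. Let $K$ be a complete discretely valued field of characteristic $0$, with algebraically closed residue field $k$ of characteristic $p$ and absolute ramification index $e$. Normalize $\operatorname{val}(p)=1$. Let $X$ be a smooth projective curve over $O_K$ with connected fibres, and $S$ a finite set of disjoint sections. Let $f:Y\to X_{\bar K}$ be a finite cover, étale outside $S$.

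Over a sufficiently large finite extension $L/K$, the valuations of $Y$ above the generic point of the special fibre of $X$ all have ramification index $1$, by semistable reduction. Let $\delta(f)$ be the largest valuation of their differents. It does not change when $L$ is enlarged.

**Theorem B.** *Let $\nu>0$ satisfy*
$$\nu>e\Big(\delta(f)+\frac1{p-1}\Big)-1 .$$
*Then $\operatorname{Gal}(\bar K/K)^\nu$ fixes the isomorphism class of $f$, together with any given group action on $Y$ over $X$. Moreover $\delta(f)\le m$ if all orbits of a Sylow $p$-subgroup of the monodromy group on a general fibre have size at most $p^m$.*

For unramified $\mathbb Z/p^m$-covers this is Fontaine's bound [Fo] for the $p^m$-torsion of the Jacobian.

**Corollary C.**

1. *The field of moduli of a three-point cover of degree $d$ has breaks $\le\lfloor\log_pd\rfloor-1+\frac1{p-1}$ at every $p\le d$. Its root discriminant is at most*
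$$\operatorname{lcm}(1,\dots,d)\prod_{p\le d}p^{1/(p-1)}=\exp(d+o(d)).$$
2. *The field of moduli of a three-point $G$-cover has root discriminant at most $\sqrt2\,|G|$.*
3. *A three-point $G$-cover with $Y$ of genus $\ge2$ has a model for which $Y$ has stable reduction, over a finite extension of $\widehat{\mathbb Q_p^{\rm nr}}$ satisfying the bounds of Theorem A.*

### Method and credits

We join a cover to its conjugate by a family over a $p$-adic disc. Since covers with fixed branch locus do not deform, the two are isomorphic.

Reading the upper numbering from such discs is the viewpoint of Fontaine [Fo] and Abbes–Saito [AS]. As in [Fo], the term $\frac1{p-1}$ comes from divided powers. Our family is produced by a projector, similar to the one in Katz's proof of Cartier descent [Kz, §5]. It is built from the classical contracting homotopy of the Hochschild complex of a separable algebra. This proves Theorem B (§§2–4).

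To remove the term $\frac1{p-1}$ (§5), we also deform the base curve, which is harmless for a line with three marked points. The division of the line into a Kummer region and finitely many discs follows the auxiliary cover and patching method of Raynaud [R2] and Wewers [We]. We do not need to determine the stable reduction.

## 2. Interpolating between a cover and its conjugate

Put $r=\frac1{p-1}$. Fix $\nu>0$ and put $j=(\nu+1)/e$. Let $L/K$ be a finite Galois extension, large enough that all objects under discussion are defined over it. Let $\sigma\in\operatorname{Gal}(L/K)^\nu$. Our aim is to prove $\sigma^*f\cong f$ over $\bar K$.

Let $\pi$ be a uniformizer of $L$, with minimal polynomial $E(t)$ over $K$. Put
$$\mathfrak S=O_K[[t]],\qquad O_L=\mathfrak S/(E),\qquad R=O_L\langle\tau\rangle .$$
Make $R$ an $\mathfrak S$-algebra by
$$t\longmapsto\pi+\tau(\sigma\pi-\pi).$$
Since $\sigma$ lies in wild inertia, $t/\pi$ is a unit of $R$.

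For a flat $R$-algebra $\mathcal O$ and a real number $a\ge0$, put
$$J_a=J_a(\mathcal O)=\tau(\tau-1)\cdot\{x\in O_L:\operatorname{val}x\ge a\}\cdot\mathcal O .$$
Define $J_{a+}$ in the same way with a strict inequality. Then
$$E\in J_j(R).\tag{2.1}$$
Indeed, $E$ vanishes at $\tau=0,1$, and its Gauss valuation is
$$\sum_{s\in\operatorname{Gal}(L/K)}\min\big(\operatorname{val}(s\pi-\pi),\operatorname{val}(\sigma\pi-\pi)\big).$$
This is at least $(\nu+1)/e$ by [Se, IV §3, Lemma 3].

Let $\tilde{\mathfrak U}$ be a formal marked semistable curve over $\mathfrak S$, for the $(p,t)$-adic topology, not necessarily proper. Let $\mathfrak U$ be its reduction modulo $E$. For an affine open $\operatorname{Spf}\mathcal A$, write
$$A=\mathcal A/E,\qquad \mathcal A_R=\mathcal A\,\hat\otimes_{\mathfrak S}R.$$
The rigid generic fibre $\mathcal U$ of $\tilde{\mathfrak U}_R$ is a smooth family of curves over the disc $\Delta=\operatorname{Sp}L\langle\tau\rangle$. Its fibres at $0$ and $1$ are $\mathfrak U_L$ and $\sigma^*\mathfrak U_L$.

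**Definition.** Let $Y\to\mathfrak U_L$ be a finite cover, étale off the marked points. An *interpolation* of $Y$ is a finite normal cover of $\mathcal U$, étale off the marked sections, together with identifications (off the marked points) of its fibres at $0$ and $1$ with $Y$ and $\sigma^*Y$. If a group acts on $Y$, an *equivariant* interpolation carries an action compatible with both identifications.

**Lemma 2.1.** *Two $\mathcal U$-morphisms between interpolations which agree at $\tau=0$ are equal.*

*Proof.* The ring $\mathcal A_R/\pi=(A/\pi)[\tau]$ is reduced. So the idempotents of $\mathcal A_R[1/p]$ lie in $\mathcal A_R$ and correspond to those of $A/\pi$. Hence every connected component meets $\tau=0$. By normality this remains true after removing the marked sections. The equalizer of two maps of finite étale covers is open and closed. ∎

**Lemma 2.2.** *Let $(X,S)$ be as in Theorem B. Consider a finite cover of $X_L^{\rm an}\times\Delta$, étale outside $S\times\Delta$, with a group action. Off $S$, its fibres at $0$ and $1$ are equivariantly isomorphic over $\bar K$.*

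*Proof.* By Grothendieck's existence theorem, applied to formal models of coherent sheaves, the cover is algebraic over $L\langle\tau\rangle$. It descends to a finitely generated $L$-subalgebra. The spectrum of this subalgebra is connected and has a rational point, so it is geometrically connected. Now apply the Künneth formula for fundamental groups in characteristic $0$ [SGA1, XIII 4.6]. ∎

## 3. The canonical interpolation

In this section $\tilde{\mathfrak U}$ is smooth over $\mathfrak S$. We fix an integer $a_0\ge0$ such that $\delta=\operatorname{val}(\pi^{a_0})$ satisfies
$$j>\delta+r .\tag{3.1}$$

### 3.1. A convergent projector

Let $\mathcal P$ be a polynomial ring in finitely many variables over $\mathbb Z[c]$, where $c$ is an indeterminate. Let $Z\subset\operatorname{Spec}\mathcal P_{\mathbb Q}[1/c]$ be a smooth closed subscheme, with ideal $I$.

Call a $\mathbb Z[c]$-derivation $\Theta$ of $\mathcal P$ an *Euler field* for $Z$ if the vector field $\Theta$ vanishes on $Z$, and its linear part at each geometric point of $Z$ induces multiplication by $c$ on the normal space.

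**Lemma 3.1.** *Let $\Theta$ be an Euler field. Let $\alpha:\mathcal P\to\mathcal A$ be a homomorphism with $\alpha(c)=t^{a_0}$ which induces an $A[1/p]$-point of $Z$. For $F\in\mathcal P$ put*
$$F_0=F,\qquad F_i=\Theta(\Theta-c)\cdots(\Theta-(i-1)c)F.$$
*Then*
$$\alpha^\natural(F)=\sum_{i\ge0}(-1)^i\frac{\alpha(F_i)}{i!\,\alpha(c)^i}$$
*converges in $\mathcal A_R$. The map $\alpha^\natural$ is a ring homomorphism, is congruent to $\alpha$ modulo $J_{0+}$, and induces an $\mathcal A_R[1/p]$-point of $Z$.*

*Proof.* Put $\theta=\Theta/c$. This derivation takes values in $I$ and is the identity on $I/I^2$. Hence $(\theta-i)I^i\subset I^{i+1}$, and so $F_i\in\mathcal P\cap I^i$.

The ring $\mathcal A/E^i$ has no $p$-torsion or $t$-torsion. Therefore $\alpha(F_i)\in E^i\mathcal A$. By (2.1) and the inequality $\operatorname{val}(i!)\le ir$, the $i$-th term lies in $J_{i(j-\delta-r)}$ for $i\ge1$. This gives the convergence and the congruence.

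Multiplicativity follows from the Leibniz rule
$$\binom\theta i(FF')=\sum_{l}\binom\theta lF\cdot\binom\theta{i-l}F'.$$

Finally, let $F\in\mathcal P\cap I$. We have $\sum_{i\le m}(-1)^i\binom\theta i=(-1)^m\binom{\theta-1}m$, and
$$(\Theta-c)\cdots(\Theta-mc)F\in\mathcal P\cap I^{m+1}.$$
By the same estimate, the partial sums tend to $0$. So $\alpha^\natural(F)=0$. ∎

### 3.2. An Euler field for étale algebras

Let $V$ be a free $\mathbb Z$-module of rank $d$ with a distinguished basis vector $1$. Consider the affine space of triples $(c,\mu,\varepsilon)$, where $\mu(u,v)=uv$ is a bilinear multiplication on $V$ with two-sided identity $1$, and $\varepsilon=\sum x_i\otimes y_i\in V\otimes V$. Put
$$\begin{aligned}
a(u,v,w)&=(uv)w-u(vw),\\
b(u)&=\textstyle\sum_l (ux_l\otimes y_l-x_l\otimes y_lu),\\
m&=\textstyle\sum_l x_ly_l-c\cdot 1 .
\end{aligned}$$

Over $\mathbb Q[c^{\pm1}]$, let $Z$ be the reduced closed subscheme where $\mu$ is commutative and $a=b=m=0$. Its points are the étale algebra structures on $V$, with $\varepsilon=c\,\mathbf e$, where $\mathbf e$ is the diagonal idempotent. Geometrically $Z$ is one orbit under $\mathbb G_m\times\operatorname{Stab}_{GL(V)}(1)$, so it is smooth.

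Consider also the affine space of tuples $(c,\mu,\varepsilon,\mu',\varepsilon',\psi)$, where $\psi:V\to V$ is linear and $\psi(1)=1$. Put
$$q(u,v)=\psi\mu(u,v)-\mu'(\psi u,\psi v).$$
Let $Z'$ be the reduced closed subscheme where both triples lie in $Z$, $q=0$, and $(\psi\otimes\psi)\varepsilon=\varepsilon'$. The last equation forces $\psi$ to be invertible. So $Z'$ is again one orbit, and is smooth.

**Lemma 3.2.** *The first two formulas below define an Euler field for $Z$:*
$$\begin{aligned}
(\Theta\mu)(v,w)&=-\textstyle\sum_i x_i\,a(y_i,v,w),\\
\Theta\varepsilon&=\textstyle\sum_i x_i\cdot b(y_i)+m\cdot\varepsilon-\sum_{i,l}x_l\otimes a(x_i,y_i,y_l),\\
(\Theta\psi)(v)&=-\textstyle\sum_i\mu'\big(\psi x_i,\,q(y_i,v)\big).
\end{aligned}$$
*Together with their primed copies and the third formula, they define an Euler field for $Z'$. Here the dot is left multiplication on the first tensor factor.*

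*Proof.* The formulas respect the conditions on $1$, and they vanish on $Z$, respectively $Z'$. Take a tangent vector $(\dot c,\dot\mu,\dot\varepsilon)$ to the ambient space at a point of $Z$. Put
$$\phi(v)=\sum x_i\,\dot\mu(y_i,v),\qquad (D\phi)(v,w)=\phi(v)w+v\phi(w)-\phi(vw),$$
and $\phi_2=\phi\otimes1+1\otimes\phi$. Note that $\phi(1)=0$. We use repeatedly that $\varepsilon$ is symmetric and that $(v\otimes1)\varepsilon=(1\otimes v)\varepsilon$.

From
$$\dot a(u,v,w)=\dot\mu(u,v)w+\dot\mu(uv,w)-u\dot\mu(v,w)-\dot\mu(u,vw)$$
we see that the linear part of $\Theta\mu$ is $c\dot\mu-D\phi$.

Next put $s=\sum\dot\mu(x_i,y_i)$ and $T=\sum_{i,l}x_ix_l\otimes\dot\mu(y_i,y_l)$. Then
$$\begin{aligned}
\textstyle\sum x_i\cdot\dot b(y_i)&=(\phi\otimes1)\varepsilon-T+c\dot\varepsilon-\mu(\dot\varepsilon)\cdot\varepsilon,\\
\dot m\cdot\varepsilon&=(s+\mu(\dot\varepsilon)-\dot c)\cdot\varepsilon,\\
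\textstyle\sum x_l\otimes\dot a(x_i,y_i,y_l)&=s\cdot\varepsilon-(1\otimes\phi)\varepsilon-T .
\end{aligned}$$
So the linear part of $\Theta\varepsilon$ is $c\dot\varepsilon+\phi_2\varepsilon-\dot c\,\varepsilon$. Altogether, the linear part of $\Theta$ is
$$c\,(\dot c,\dot\mu,\dot\varepsilon)-\big(c\dot c,\ D\phi,\ \dot c\,\varepsilon-\phi_2\varepsilon\big).$$
The second vector is tangent to $Z$: it comes from scaling $(c,\varepsilon)$ and from the infinitesimal change of basis $\phi$. This proves the assertion for $Z$.

For $Z'$, we have
$$\dot q(u,v)=\dot\psi(uv)+\psi\dot\mu(u,v)-\dot\mu'(\psi u,\psi v)-\dot\psi(u)\psi(v)-\psi(u)\dot\psi(v).$$
In $\sum\psi(x_i)\dot q(y_i,v)$ the first and fourth terms cancel. So the linear part of $\Theta\psi$ is $c\dot\psi-(\psi\phi-\phi'\psi)$. The term $\psi\phi-\phi'\psi$ is the effect on $\psi$ of the changes of basis $\phi$ and $\phi'$, as required. ∎

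Call a finite locally free $A$-algebra $B$ *$\delta$-separable* if $B[1/p]$ is étale over $A[1/p]$ and $\pi^{a_0}\mathbf e\in B\otimes_AB$.

**Proposition 3.3.** *To each $\delta$-separable $B$ one can attach an interpolation $B^\natural$ of $B[1/p]$, compatibly with restriction to open subsets, with the following properties.*

(a) *A homomorphism $\psi:B\to B'$ of $\delta$-separable algebras which becomes bijective after inverting $p$ induces a unique isomorphism $B^\natural\to B'^\natural$ with fibres $\psi$ and $\sigma^*\psi$.*

(b) *If $B$ lifts to a finite locally free commutative $\mathcal A$-algebra $\tilde B$, then $B^\natural=\tilde B\otimes_{\mathcal A}\mathcal A_R[1/p]$.*

*Proof.* Locally, choose a basis of $B$ containing $1$. Lift the coordinates of $(\mu,\pi^{a_0}\mathbf e)$ arbitrarily to $\mathcal A$. With $c\mapsto t^{a_0}$ this defines $\alpha$. By Lemmas 3.1 and 3.2, $\alpha^\natural$ defines an étale $\mathcal A_R[1/p]$-algebra with the required fibres.

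Given $\psi$, lift its matrix as well and use $Z'$. The Euler field for $Z'$ restricts to the one for $Z$ on both sets of variables. So we obtain the isomorphism in (a), and it is unique by Lemma 2.1. Taking $\psi=\mathrm{id}$ shows that $B^\natural$ is independent of the choices, up to unique isomorphism. Hence the local constructions glue.

For (b), take $\alpha(\mu)$ to be the multiplication of $\tilde B$. The ideal generated by the coordinates of the associator $a$ contains the coordinates of $\Theta\mu$. As $a$ depends only on $\mu$, this ideal is stable under $\Theta$. It is killed by $\alpha$, so $\alpha^\natural(\mu)=\alpha(\mu)$. ∎

The formulas of Lemma 3.2 are invariant under changes of basis fixing $1$. Suppose that $\mathcal A$ and $B$ are graded by $\mathbb Z/N$, and that we choose homogeneous bases and lifts. Then $\Theta$ has degree zero. So $B^\natural$ is graded, and graded maps in (a) give graded isomorphisms.

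### 3.3. Branch points

**Proposition 3.4.** *Let $Y\to\mathfrak U_L$ be a finite normal cover, étale off the marked points. Suppose that above each generic point of the special fibre of $\mathfrak U$ the ramification indices are $1$ and the differents have valuation $\le\delta$. Then $Y$ has an interpolation, equivariant for any group acting on $Y$ over $\mathfrak U_L$. On affine opens without marked points it equals $B^\natural$, where $B$ is the normalization of $A$ in $Y$.*

We call this the *canonical interpolation*.

*Proof.* The ring $A$ is regular of dimension two, so $B$ is locally free. At a generic point of the special fibre, $\mathbf e=\sum b_i\otimes b_i^*$ for a basis $(b_i)$ and its trace-dual basis. There $\pi^{a_0}b_i^*$ is integral, by the hypothesis on the different. If the open has no marked points, $\pi^{a_0}\mathbf e$ is thus integral at all primes of height one. Hence $B$ is $\delta$-separable, and Proposition 3.3 applies.

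Near a marked point, choose an étale coordinate $x\in\mathcal A$ whose zero locus is the marked section. Let $N$ be a multiple of the ramification indices over this point. Put $\mathcal A'=\mathcal A[x^{1/N}]$. This ring is smooth over $\mathfrak S$ and graded by $\mathbb Z/N$.

By Abhyankar's lemma, the normalization $B'_L$ of $B\otimes_AA'[1/p]$ is étale over $A'[1/p]$. It is also graded. Put
$$B'=B'_L\cap(B\otimes_AA')[1/x].$$
This graded algebra is the direct image of a vector bundle on the complement of $\{\pi=x=0\}$. So it is finite and reflexive, hence locally free over $A'$. It is $\delta$-separable, since this holds after inverting $\pi$ and after inverting $x$. Locally on $\operatorname{Spf}A$ it has a homogeneous basis containing $1$.

The degree-zero part of $B'^\natural$ is then an interpolation of $Y$. On formal opens where $x$ is invertible we have $B'=B\otimes_AA'$. There the degree-zero part agrees with $B^\natural$, by the graded form of Proposition 3.3(a).

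Choose the charts so that each marked point lies in only one of them. The local interpolations glue, and the group action extends, by Proposition 3.3(a) and Lemma 2.1. ∎

## 4. Differents, and the proof of Theorem B

In this section $F'/F$ is a finite extension of complete discretely valued fields containing $L$. Both have uniformizer $\pi$, and their residue fields are function fields of one variable over $k$. Write $\delta(F'/F)$ for the valuation of the different; it is additive in towers. If $F'/F$ is Galois, its inertia group is a $p$-group whose fixed field is unramified over $F$.

**Lemma 4.1.**

(i) $\delta(F'/F)\le\operatorname{val}[F':F]$.

(ii) *If $F'/F$ is Galois with non-cyclic inertia group of order $p^n$, then $\delta(F'/F)\le n-1+\frac1p$.*

*Proof.* (i) The inverse different is generated by some $\pi^{-a}$. Its trace $[F':F]\pi^{-a}$ must be integral.

(ii) A non-cyclic $p$-group has a quotient $(\mathbb Z/p)^2$. By (i), it suffices to prove $\delta\le1+\frac1p$ when the Galois group and the inertia group both equal $(\mathbb Z/p)^2$.

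A purely inseparable extension of function fields of one variable over $k$ is simple. So $O_{F'}=O_F[z]$ for some $z$, and $\delta=\sum_{g\ne1}\operatorname{val}(gz-z)$. Thus $\delta=\sum_Q\delta(F'/F'^Q)$, where $Q$ runs over the $p+1$ subgroups of order $p$. By (i), $\delta-\delta(F'/F'^Q)\le1$ for each $Q$. Summing over $Q$ gives $p\delta\le p+1$. ∎

**Proof of Theorem B.** The hypothesis on $\nu$ says that $j>\delta(f)+r$. Apply Proposition 3.4 to the formal completion of $X\otimes_{O_K}\mathfrak S$. Then $\mathcal U=X_L^{\rm an}\times\Delta$, and Lemma 2.2 gives $\sigma^*f\cong f$ equivariantly.

Each local degree $[F':F]$ is the size of an orbit of a subgroup of the monodromy group. Its $p$-part is at most the size of an orbit of a Sylow $p$-subgroup of that subgroup. So Lemma 4.1(i) gives $\delta(f)\le m$. ∎

For cyclic inertia we use the standard normal form of Kummer extensions of degree $p$ (compare [He]).

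**Lemma 4.2.** *Suppose that $F$ is unramified over the Gauss completion of $L(x)$, and put $\partial=d/dx$. Suppose that $L$ contains the $p^n$-th roots of unity, and that $F'=F(y)$ has degree $p^n$, with $y^{p^n}=u\in O_F^\times$. Put $s=\operatorname{val}(\partial u/u)$.*

(i) *If $s\ge1$, then $\delta(F'/F)\le n-1+\frac1p$.*

(ii) *If $s<1$, then the inertia group is the whole Galois group, and $\delta(F'/F)\le n-\frac{p-1}ps$. Moreover*
$$u=a^p(1+\rho^pb)$$
*with $a\in O_F^\times$, $b\in O_F$, and $\rho$ a power of $\pi$ of valuation $s/p$.*

*Proof.* Let $F_1=F(y^{p^{n-1}})$. Choose $a\in O_F^\times$ maximizing $s'=\operatorname{val}(u/a^p-1)$. Since $u$ is not a $p$-th power, $s'\le pr$. If $s'=pr$, then $F_1/F$ is unramified and $s\ge1$, and we are done by Lemma 4.1(i).

Suppose $s'<pr$. Then $y^{p^{n-1}}/a-1$ has valuation $s'/p$. So we can write $u=a^p(1+\rho^pb)$ with $\rho$ a power of $\pi$ of valuation $s'/p$. By maximality the residue of $b$ is not a $p$-th power, so $\partial b$ is a unit. The formula
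$$\frac{\partial u}u=p\frac{\partial a}a+\frac{\rho^p\,\partial b}{1+\rho^pb}$$
shows that $\min(s,1)=\min(s',1)$.

The element $z=(y^{p^{n-1}}/a-1)/\rho$ satisfies $((1+\rho z)^p-1)/\rho^p=b$, which reduces to $\bar z^p=\bar b$. Hence $F_1/F$ has inseparable residue extension. As the Galois group of $F'/F$ is cyclic, it equals its inertia group. Also $O_{F_1}=O_F[z]$, so $\delta(F_1/F)=1-\frac{p-1}ps'$. Now apply Lemma 4.1(i) to $F'/F_1$. ∎

### Reduction of Theorem A to the cyclic case

From now on $K=\widehat{\mathbb Q_p^{\rm nr}}$, so $e=1$, and $f$ is a three-point $G$-cover. By Wewers's theorem we may assume $n\ge2$. Let $\eta_0$ be a point of the Berkovich curve $Y^{\rm an}$ above the Gauss point, with inertia group $P$.

If $|P|<p^n$, or if $P$ is not cyclic, Lemma 4.1 gives $\delta(f)\le n-1+\frac1p$. By Theorem B, the breaks are then at most
$$n-2+\tfrac1p+r.\tag{4.1}$$
This proves part (3). The number (4.1) is less than $n-1$ for odd $p$, and equals $n-\frac12$ for $p=2$.

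Now let $P=\langle g\rangle$ be cyclic of order $p^n$. Choose a primitive $p^n$-th root of unity $\zeta$ and a rational function $y\ne0$ on $Y$ with $gy=\zeta y$. Put $u=y^{p^n}$.

For a point $\eta\in Y^{\rm an}$ of type 2, choose a coordinate $x$ on $\mathbb P^1$ whose Gauss point is $f(\eta)$, and put
$$s(\eta)=\operatorname{val}_\eta\Big(\frac{du}{u\,dx}\Big).$$
This does not depend on $x$. If $P$ fixes $\eta$, then $P$ is a Sylow subgroup of the decomposition group, so it contains the inertia group. Lemma 4.2 then applies to $Y\to Y/P$ at $\eta$, after scaling $y$ by a constant.

If $s(\eta_0)\ge1$, we again obtain the bound (4.1). So the bounds in Theorem A follow from the next statement.

**Proposition 4.3.** *Suppose that $n\geq 2$, that $P$ is cyclic of order $p^n$, and that $s(\eta_0)<1$. If $j>n$ and $j>n-1+\frac1p+r$, then $\sigma^*f\cong f$ as $G$-covers over $\bar K$.*

## 5. Proof of Proposition 4.3

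Since $\nu=j-1>n-1$, we have $\sigma\zeta=\zeta$ [Se, IV §4].

### 5.1. The region where the inertia group is $P$

Choose a finite $G$-stable set of points of $Y$ containing $f^{-1}\{0,1,\infty\}$ and the zeros and poles of $y$. Take a $G$-equivariant semistable model in which these points specialize to distinct smooth points. Quotients of this model by subgroups of $G$ are semistable [R1, Appendice].

Let $\Sigma\subset Y^{\rm an}$ be its skeleton, that is, its metric dual graph. After subdivision, $G$ acts on $\Sigma$ without inversions. Then $T=\Sigma/G$ is a tree having the Gauss point as a vertex.

Along an edge, $s(\eta)=\operatorname{val}_\eta\big((x-a)\,du/(u\,dx)\big)$ for a fixed coordinate $x$ and a suitable constant $a$. So $s$ extends to a continuous piecewise affine function on $\Sigma$. Subdivide equivariantly so that $s$ is affine on each edge. Choose a rational number $\gamma$, different from the values of $s$ at the vertices, such that
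$$s(\eta_0)<\gamma<1,\qquad j>\delta+r,\quad\text{where }\ \delta:=n-\tfrac{p-1}p\gamma .$$
This is possible because $j>n-1+\frac1p+r$. Subdivide equivariantly once more, at the finitely many points where $s=\gamma$. We take $L$ large enough for all these choices.

Let $\Sigma'$ be the connected component of $\eta_0$ in
$$\{\eta\in\Sigma:\ P\text{ fixes }\eta,\ \ s(\eta)\le\gamma\}.$$
It is a subgraph. By Lemma 4.2(ii), the inertia group at each of its vertices is $P$. So $P$ fixes every edge of $\Sigma$ at such a vertex. There are therefore two kinds of vertices in $\Sigma'$.

* If $s(\eta)<\gamma$, all edges of $\Sigma$ at $\eta$ lie in $\Sigma'$.
* If $s(\eta)=\gamma$, there are two edges of $\Sigma$ at $\eta$, and exactly one lies in $\Sigma'$. We call $\eta$ a *boundary vertex*.

Suppose that $h\in G$ and that $h\Sigma'$ meets $\Sigma'$. Comparing inertia groups shows that $h$ normalizes $P$. Then
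$$hy=y^{a_h}f_h,\tag{5.1}$$
with $a_h$ an integer prime to $p$ and $f_h$ a function on $Y/P$. Hence $h(du/u)=a_h\,du/u+p^n\,df_h/f_h$. So $h$ preserves the function $\min(s,1)$ on the fixed locus of $P$, and $h\Sigma'=\Sigma'$.

Let $G_0$ be the stabilizer of $\Sigma'$. By Schur–Zassenhaus, $G_0=P\rtimes H$ with $p\nmid|H|$. We have shown that $T'=\Sigma'/G_0$ is a subtree of $T$, and that its preimage is a disjoint union of translates of $\Sigma'$.

Let $\mathfrak X$ be the formal semistable model of $(\mathbb P^1;0,1,\infty)$ with dual graph $T'$. Call the components corresponding to boundary vertices *boundary components*.

A boundary component $C$ has a single node. Removing it leaves a smooth formal open $V_C$, whose generic fibre is a closed disc. By Lemma 4.2(ii), the differents above the generic point of $C$ have valuation at most $\delta$. So Proposition 3.4 applies over $V_C$.

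Let $\mathfrak X^\circ\subset\mathfrak X$ be obtained by removing, from each boundary component, the point corresponding to the edge that leaves $T'$. It is also an open subscheme of the model with dual graph $T$. Its preimage in the model of $Y$ is $\operatorname{Ind}_{G_0}^G\mathfrak Y^\circ$, where $\mathfrak Y^\circ$ has dual graph $\Sigma'$. Put $\mathfrak Z=\mathfrak Y^\circ/P$, marked at the points above $0,1,\infty$. We record two facts.

* The group $H$ acts generically freely on the special fibre of $\mathfrak Z$, with quotient $\mathfrak X^\circ$. As $p\nmid|H|$, the map $\mathfrak Z\to\mathfrak X^\circ$ is a tame admissible cover, that is, it is Kummer log étale.
* On the generic fibre of $\mathfrak Y^\circ$, the zeros and poles of $y$ lie above $0,1,\infty$. Indeed, $P$ acts trivially on the special fibre of $\mathfrak Y^\circ$, and our chosen points have distinct specializations. So those that specialize to $\mathfrak Y^\circ$ are fixed by $P$, and are ramification points.

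### 5.2. Kummer interpolations

Give $\mathfrak S$ and $O_L$ the log structures generated by $t$ and $\pi$. Log smooth curves are unobstructed, and log étale covers lift uniquely along exact nilpotent thickenings [Ka, 3.14]. So $\mathfrak X$ lifts to a marked semistable formal curve $\tilde{\mathfrak X}$ over $\mathfrak S$; a node $x_1x_2=\pi^a$ lifts to $x_1x_2=t^a$. The cover $\mathfrak Z$ lifts to an $H$-cover $\tilde{\mathfrak Z}\to\tilde{\mathfrak X}^\circ$. We fix these lifts.

Let $W\subset\mathfrak X^\circ$ be an affine open, with preimages $\operatorname{Spf}D\subset\mathfrak Z$ and $\operatorname{Spf}\mathcal D\subset\tilde{\mathfrak Z}$. Let $M$ and $\tilde M$ be the groups of global sections of the groupified log structures on these two opens.

Thus $M$ consists of the meromorphic functions that are invertible off the special fibre and the marked sections. Elements of $\tilde M$ are invertible off $t=0$ and the marked sections. Since $W$ is affine, there is an exact sequence of $H$-modules
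$$1\to1+E\mathcal D\to\tilde M\to M\to1 .$$

We have $u,f_h\in M$. The group $\Lambda$ generated by $M$ and $y$ is an extension of $H$-modules
$$1\to M\to\Lambda\to Q\to 1,$$
where $Q$ is cyclic of order $p^n$.

The group $\operatorname{Ext}^2_{\mathbb Z[H]}(Q,1+E\mathcal D)$ vanishes. Indeed, it is killed by $p^n$. It is also killed by $|H|$, by restriction and corestriction, because $\operatorname{Ext}^2_{\mathbb Z}=0$. Hence $\Lambda$ lifts to an extension $\tilde\Lambda$ of $Q$ by $\tilde M$.

Choose $\tilde y\in\tilde\Lambda$ above $y$, and put $\tilde u=\tilde y^{p^n}\in\tilde M$. Adjoin $\tilde y$ to $\mathcal D_R[1/p]$ off the marked sections, and normalize along them. The group $H$ acts through $\tilde\Lambda$, and we let $g\tilde y=\zeta\tilde y$. Since $\sigma\zeta=\zeta$, we obtain a $G_0$-equivariant interpolation of the generic fibre of $\mathfrak Y^\circ$ over $W$. We call it a *Kummer interpolation*.

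For two Kummer interpolations over the same open, the ratio of the functions $\tilde u$ lies in $1+E\mathcal D$. It therefore lies in $1+J_j(\mathcal D_R)$.

### 5.3. Gluing by a change of coordinate

Call a nonempty affine open $W$ of one component of $\mathfrak X^\circ$ *good* if

* it contains no node and no marked point;
* it has an étale coordinate $x$;
* with $\partial=d/dx$, we have $\partial u/u\in c_0D^\times$, where $c_0\in O_L$ has valuation $s\le\gamma$.

Every component has good opens, since $s$ is $G_0$-invariant on $\Sigma'$. Write $\operatorname{Spf}\mathcal A\subset\tilde{\mathfrak X}$ for the lift of $W$, and lift $x$ to $\mathcal A$. Then $\mathcal D/\mathcal A$ is finite étale and $H$-Galois. Put
$$\kappa=\frac{p\gamma}{p-1},\qquad\text{so that}\quad \kappa<2<j .$$

**Lemma 5.1.** *Let $W$ be good, and let $\mathcal Y_1$ be a Kummer interpolation over $W$, with $\tilde y^{p^n}=\tilde u$. Let $\mathcal Y_2$ be another $G_0$-equivariant interpolation with $P$-quotient $\mathcal D_R[1/p]$. Suppose that $\mathcal Y_2$ is given by $y_2^{p^n}=u_2$, where $gy_2=\zeta y_2$ and $y_2$ agrees with $\tilde y$ at $\tau=0,1$. Suppose that*
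$$u_2/\tilde u\in1+J_{\kappa+}(\mathcal D_R).$$
*Then there are an $R$-automorphism $\varphi$ of $\mathcal A_R$, congruent to the identity modulo $J_{0+}$, and an equivariant isomorphism $\mathcal Y_1\cong\mathcal Y_2$ over $\varphi$ which is the identity at $\tau=0,1$.*

*Proof.* **Step 1: reduction to an eigenspace.** The group $\mathcal K=1+J_{0+}(\mathcal D_R)$ is a $\mathbb Z_p[H]$-module. Let $\chi:H\to\mathbb Z_p^\times$ be the character lifting $h\mapsto a_h\bmod p^n$. Let $e_\chi\in\mathbb Z_p[H]$ be its idempotent.

Put $w=u_2/\tilde u$. Both $\tilde y$ and $y_2$ satisfy relations of the form (5.1). So $h(w)/w^{a_h}=q_h^{p^n}$, where $q_h\in\mathcal D_R[1/p]$ equals $1$ at $\tau=0,1$. Since $\mathcal D_R/\pi$ is reduced, $q_h$ is integral and congruent to $1$ modulo $\pi$. Thus $q_h\in\mathcal K$, and
$$w\equiv e_\chi w\pmod{\mathcal K^{p^n}}.$$

For $\xi_0\in J_{0+}(\mathcal A_R)$, there is a unique automorphism $\varphi$ of $\mathcal A_R$ congruent to the identity with $\varphi(x)=x+\xi_0$. It extends to $\mathcal D_R$, commutes with $H$, and is given by the Taylor series $\sum\xi_0^i\partial^i/i!$. The operators $\partial^i/i!$ preserve $\mathcal D_R$, because $x$ is an étale coordinate. As for $w$, we have
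$$\varphi(\tilde u)/\tilde u\equiv e_\chi(\varphi(\tilde u)/\tilde u)\pmod{\mathcal K^{p^n}}.$$

It suffices to find $\xi_0$ with $e_\chi(\varphi(\tilde u)/\tilde u)=e_\chi w$. For then $\varphi(\tilde u)=u_2F^{p^n}$ with $F\in\mathcal K$, and $\tilde y\mapsto Fy_2$ is the required isomorphism. It is equivariant by Lemma 2.1.

**Step 2: solving the equation.** The group $1+\xi\mathcal D_R[[\xi]]$ is a $\mathbb Z_p[H]$-module, with $H$ acting on coefficients. In it put
$$\Phi(\xi)=e_\chi\Big(\sum_{i\ge0}\frac{\partial^i\tilde u}{i!\,\tilde u}\,\xi^i\Big).$$
We must solve $\Phi(\xi_0)=e_\chi w$.

The series $\Phi'/\Phi$ is the Taylor expansion of $e_\chi(\partial\tilde u/\tilde u)$, where $e_\chi$ now acts additively. By the lift of (5.1), this element is congruent to $\partial\tilde u/\tilde u$ modulo $p^n$. Also $\partial\tilde u/\tilde u$ reduces to $\partial u/u$ modulo $E$. Since $s<1$ and $s<j$, it follows that $\Phi'\in c_0\,\mathcal D_R[[\xi]]^\times$. Hence
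$$\Phi(\xi)=1+c_1\xi+c_0\xi^2\Phi_1(\xi)+\xi^p\Phi_2(\xi),$$
with $c_1\in c_0\mathcal D_R^\times$ and $\Phi_1,\Phi_2\in\mathcal D_R[[\xi]]$.

We have $e_\chi w\in1+J_{\kappa'}$ for some $\kappa'>\kappa$ in the value group of $L$. Then $(p-1)(\kappa'-s)>s$. Therefore
$$\xi\longmapsto c_1^{-1}\big(e_\chi w-1-c_0\xi^2\Phi_1(\xi)-\xi^p\Phi_2(\xi)\big)$$
is a contraction of $J_{\kappa'-s}(\mathcal D_R)$ into itself. So the equation has a unique solution $\xi_0$ in this ideal.

Finally, $h\Phi=\Phi^{\chi(h)}$ and $h(e_\chi w)=(e_\chi w)^{\chi(h)}$ for $h\in H$. So $h\xi_0$ is also a solution. By uniqueness $\xi_0$ is $H$-invariant, and lies in $J_{0+}(\mathcal A_R)$. ∎

### 5.4. Comparison on a boundary component

**Lemma 5.2.** *Let $W$ be a sufficiently small good open of a boundary component. The canonical interpolation of $Y$ over $W$ has the form $\operatorname{Ind}_{G_0}^G\mathcal Y_2$, where $\mathcal Y_2$ satisfies the hypotheses of Lemma 5.1 with respect to any Kummer interpolation.*

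*Proof.* **Step 1: an explicit description.** Divide $y$ by a locally constant power of $\pi$, and $\tilde y$ by the same power of $t$, so that $u\in D^\times$. By Lemma 4.2(ii), for $W$ small enough,
$$u=a^p(1+\rho^pb),\qquad a\in D^\times,\quad b\in D,\quad \rho=\pi^l,\quad\operatorname{val}\rho=\gamma/p .$$
Put $\Psi(Z)=((1+\rho Z)^p-1)/\rho^p\in O_L[Z]$ and $\delta_1=1-(p-1)\operatorname{val}\rho$. Consider the order
$$B_1=D[z,y]\big/\big(\Psi(z)-b,\ \ y^{p^{n-1}}-a(1+\rho z)\big)$$
in the algebra of $\mathfrak Y^\circ$ over $W$.

The derivatives of the two equations are units times constants of valuation $\delta_1$ and $n-1$. For a monogenic algebra, the derivative of the equation clears the denominator of $\mathbf e$, and such denominators multiply in towers. Since $\delta_1+n-1=\delta$, the algebra $B_1$ is $\delta$-separable.

Choose lifts $\tilde a,\tilde b\in\mathcal D$ and a monic lift $\tilde\Psi\in\mathfrak S[Z]$, and put $\tilde\rho=t^l$. They give a locally free lift of $B_1$. Apply Proposition 3.3(a) and (b) to the product of translates of $B_1$ indexed by $G/G_0$. We find that the canonical interpolation is $\operatorname{Ind}_{G_0}^G\mathcal Y_2$, where $\mathcal Y_2$ has algebra
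$$\mathcal C[1/p][\hat y]\big/\big(\hat y^{p^{n-1}}-\tilde a(1+\tilde\rho\tilde z)\big),\qquad \mathcal C=\mathcal D_R[\tilde z]/(\tilde\Psi(\tilde z)-\tilde b).$$
By Lemma 2.1, the inclusion of $\mathcal D_R[1/p]$ in this algebra is $G_0$-equivariant.

**Step 2: the bottom layer.** Put $\Psi_*(Z)=((1+\tilde\rho Z)^p-1)/\tilde\rho^p\in R[Z]$. The polynomial $\tilde\rho^{p-1}(\tilde\Psi-\Psi_*)$ comes from $E\,\mathfrak S[Z]$. Hence
$$\Psi_*(\tilde z)-\tilde b\in J_{j-1+\delta_1}(\mathcal C).$$
The derivative $\Psi_*'(\tilde z)$ is a unit times a constant of valuation $\delta_1$, and $\delta_1<1<j-1$. By Hensel's lemma there is $z_*\in\tilde z+J_{j-1}(\mathcal C)$ with $\Psi_*(z_*)=\tilde b$. We have $\mathcal C=\mathcal D_R[z_*]$.

Put $y_*=\tilde a(1+\tilde\rho z_*)$. Then
$$y_*^p=u_*:=\tilde a^p(1+\tilde\rho^p\tilde b),\qquad \hat y^{p^{n-1}}=y_*w,\qquad w\in1+J_{j-1+\gamma/p}(\mathcal C).$$
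The element $u_*\in\mathcal D$ lifts $u$. So $u_*/\tilde u\in1+J_j$.

**Step 3: the action of $g$.** Put $\zeta_1=\zeta^{p^{n-1}}$ and $\lambda=(\zeta_1-1)/\tilde\rho$. Then $\lambda$ is a unit times a constant of valuation $r-\gamma/p>0$. Let $g$ act on $\mathcal C$ by $gy_*=\zeta_1y_*$, that is,
$$gz_*-z_*=\lambda(1+\tilde\rho z_*).\tag{5.2}$$
Then $(g-1)\mathcal C\subset\lambda\mathcal C$, so $gw/w\in1+J_{j-1+r}$. Because $j>n$, the element
$$\beta=\exp\big(p^{1-n}\log(gw/w)\big)\in1+J_{r+}(\mathcal C)$$
is defined. Its logarithm has trace zero to $\mathcal D_R$, so $\beta$ has norm $1$.

The rule $\hat y\mapsto\zeta\beta\hat y$ extends $g$ to an automorphism of $\mathcal Y_2$. It agrees with the given action of $g$ at $\tau=0$. So it is that action, by Lemma 2.1.

**Step 4: Hilbert 90 with an estimate.** We claim that $\beta=gF/F$ for some $F\in1+J_{(\gamma/p)+}(\mathcal C)$.

Let $\beta'\in1+J_{r'}$ have norm $1$, where $r'>r$. By additive Hilbert 90,
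$$\log\beta'=(g-1)\phi,\qquad \phi=\sum_{i=1}^{p-1}\phi_iz_*^i,\quad \phi_i\in\mathcal D_R[1/p].$$
When the $\phi_i$ are integral, (5.2) gives
$$\lambda^{-1}(g-1)\phi\equiv\sum i\phi_iz_*^{i-1}\pmod\pi.$$
So $g-1$ is injective on elements of this form, and raises their $\pi$-adic valuation by exactly $r-\gamma/p$. The same holds in the fibres at $\tau=0,1$. It follows that $\phi\in J_{r'-r+\gamma/p}$.

Now
$$\frac{g(1+\phi)}{1+\phi}=1+\frac{\log\beta'}{1+\phi}\equiv\beta'\pmod{J_{r'+}}.$$
Dividing $\beta'$ by the left side gives an element of norm $1$ in $1+J_{r'+}$. The valuation of $L$ is discrete, so iterating this step from $\beta'=\beta$ converges. This proves the claim.

**Step 5: the Kummer generator.** Put $y_2=\hat y/F$. Then $gy_2=\zeta y_2$, and $y_2$ agrees with $\tilde y$ at $\tau=0,1$. The element
$$u_2=y_2^{p^n}=u_*\,w^p\,F^{-p^n}$$
is $P$-invariant, so it lies in $\mathcal D_R[1/p]$.

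We have $w^p\in1+J_j$, because $j>2$. We also have
$$F^p\in1+J_{\gamma+},\qquad F^{p^2}\in1+J_{\min(p\gamma,\,1+\gamma)+}.$$
Since $\min(p\gamma,1+\gamma)\ge\kappa$ and $n\ge2$, it follows that $u_2/\tilde u\in1+J_{\kappa+}(\mathcal C)$. As $\mathcal D_R$ is a direct summand of $\mathcal C$, this ratio lies in $1+J_{\kappa+}(\mathcal D_R)$. ∎

### 5.5. End of the proof

We already have an open $V_C$ for each boundary component $C$. For every other component $C$, choose a good open $V_C\subset C$ and a closed point $q_C\in V_C$.

Let $U\subset\mathfrak X^\circ$ be obtained by removing the points $q_C$ and finitely many smooth points of each boundary component. We remove enough of the latter that Lemma 5.2 applies to $U\cap V_C$. Then:

* $U$ is affine, since it contains no complete component;
* $U$ and the $V_C$ cover $\mathfrak X$;
* the $V_C$ are pairwise disjoint, and each $U\cap V_C$ is good.

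Over $U$, and over each $V_C$ with $C$ not a boundary component, take a Kummer interpolation and induce it from $G_0$ to $G$. Over the remaining $V_C$, take the canonical interpolation.

On each overlap $U\cap V_C$, Lemma 5.1 applies. For boundary components this is Lemma 5.2. For the others it follows from the last remark of §5.2, since $j>\kappa$. We obtain automorphisms $\varphi_C$ of the overlaps, and $G$-equivariant isomorphisms of the covers over them. All of these are the identity at $\tau=0,1$.

Glue the formal $R$-schemes $\tilde U_R$ and $\tilde V_{C,R}$ along the $\varphi_C$. There are no triple overlaps, so there is no cocycle condition. The result is a flat formal curve $\mathfrak X'$ over $R$. It has three disjoint sections, because no marked point lies in an overlap.

Modulo $\pi$, the curve $\mathfrak X'$ is the constant family $\mathfrak X_k\times\mathbb A^1_k$. So it is proper. An ample line bundle lifts, since the relevant $H^2$ vanishes, so $\mathfrak X'$ is algebraizable. Over $L\langle\tau\rangle$ it is a smooth curve of genus $0$ with three disjoint sections. It is therefore uniquely isomorphic to $(\mathbb P^1;0,1,\infty)$. By uniqueness, this isomorphism is the given one at $\tau=0$ and at $\tau=1$.

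The interpolations glue to a $G$-cover of $\mathbb P^{1,\rm an}\times\Delta$, étale outside $\{0,1,\infty\}\times\Delta$. Its fibres at $0$ and $1$ are $f$ and $\sigma^*f$. By Lemma 2.2 they are isomorphic over $\bar K$. This proves Proposition 4.3, and with it the bounds in Theorem A. ∎

## 6. Sharpness, and the proof of Corollary C

**Sharpness.** The cover $z\mapsto z^{p^n}$, viewed as a $\mathbb Z/p^n$-cover, has field of moduli $\mathbb Q(\zeta)$. For $p^n>2$ this field has largest break $n-1$ [Se, IV §4].

The same field occurs without marking the group. Take distinct primes $\ell,\ell'\ne p$, and consider the cover of the $x$-line given by
$$x=z^{p^n},\qquad w^{\ell\ell'}=(z-1)^\ell(z-\zeta)^{\ell'}.$$
This is a three-point cover defined over $\mathbb Q(\zeta)$. Its monodromy group is an extension of $\mathbb Z/p^n$ by an abelian group of order prime to $p$.

The field $\overline{\mathbb Q}(z)$ is the only subextension of degree $p^n$. So an isomorphism with the conjugate by $\sigma$ induces a rotation of the $z$-line. Comparing ramification indices, this rotation sends $1$ to $1$ and $\zeta$ to $\sigma\zeta$. Hence $\sigma\zeta=\zeta$, and the field of moduli is $\mathbb Q(\zeta)$. This completes the proof of Theorem A. ∎

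**Proof of Corollary C.** The bound on the breaks in (1) is Theorem B with $e=1$ and $m=\lfloor\log_pd\rfloor$.

Consider a finite Galois extension of $\mathbb Q_p$ with group $\Gamma$ and breaks $\le b$. The valuation of its different is
$$\int_{-1}^\infty\big(1-|\Gamma^\nu|^{-1}\big)\,d\nu\le b+1.$$
The root discriminant of a number field is at most that of its Galois closure. Primes not dividing the order of the monodromy group are unramified, by Beckmann's theorem. This gives the discriminant bounds in (1) and (2). The asymptotic formula in (1) follows from the prime number theorem.

For (3), choose an odd prime $\ell\ne p$. Let $Y'\to Y$ be the maximal abelian étale cover of exponent $\ell$. Then $Y'\to\mathbb P^1$ is a three-point $G'$-cover, and $G'$ has Sylow $p$-subgroups isomorphic to those of $G$. So its field of moduli $K'$ relative to $K$ satisfies the bounds of Theorem A.

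The obstruction to defining this $G'$-cover over $K'$ lies in $H^2(K',Z(G'))$ [DD]. It vanishes, because $K'$ has cohomological dimension $1$. For the resulting model, $Y'\to Y$ is a torsor under a constant group. Hence Galois acts trivially on $H^1(Y_{\bar K},\mathbb Z/\ell)$. By Raynaud's criterion [SGA7, IX 4.7], the Jacobian of $Y$ has semistable reduction over $K'$. So $Y$ has stable reduction over $K'$, by [DM, Theorem 2.4]. ∎
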